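# The Muskat problem with viscosity contrast at the $C^1$ threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove local well-posedness of the Muskat problem for large data of scaling-critical regularity, in any dimension, with any number of layers and arbitrary viscosities. Without surface tension, the problem is well posed in the endpoint space $B^1_{\infty,1}$ under the Rayleigh–Taylor condition. Existence and uniqueness extend to Rayleigh–Taylor stable $C^1$ interfaces that generate a bounded velocity. With surface tension, the problem is well posed for all uniformly $C^1$ interfaces. In both cases the interfaces become analytic instantly.

## 1. Introduction

### 1.1 The problem

Let $d,N\ge1$, $H\in(0,\infty]$ and $\alpha\in(0,1)$. Points are $(x,y)\in\mathbb R^d\times\mathbb R$, and $e=(0,1)$. A *configuration* is $f=(f_1,\dots,f_N)\in W^{1,\infty}(\mathbb R^d)^N$ whose gaps $\inf(f_j-f_{j-1})$ are positive, where $f_0=-H$. Put $f_{N+1}=\infty$ and $n_j=(-\nabla f_j,1)$.

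The layer $\Omega_j=\{f_j<y<f_{j+1}\}$, $0\le j\le N$, contains a fluid of viscosity $\mu=\mu_j>0$ and specific weight $\gamma=\gamma_j\in\mathbb R$. The top layer may instead be air. Then $\mu_N=\gamma_N=0$, and pressure and velocity are zero there. The fluid region $\Omega$ is accordingly $\{y>-H\}$ or $\{-H<y<f_N\}$.

With $\pm$ denoting traces from above and below, the velocity $v=v[f,b]$ solves
$$
\begin{gathered}
\mu v=-\nabla p-\gamma e\ \text{ in each layer},\qquad \operatorname{div}v=0\ \text{ in }\Omega,\\
p^--p^+=-\sigma_j\mathcal K(f_j)\ \text{ on }y=f_j,\qquad p=b\ \text{ on }y=-H,
\end{gathered}\tag{1}
$$
where $\mathcal K(g)=\operatorname{div}\big(\nabla g/\sqrt{1+|\nabla g|^2}\big)$. The condition at infinity is
$$\|v\|_{\mathcal M}^2:=\sup_{B_R\subset\mathbb R^{d+1}}R^{-d}\int_{B_R}|v|^2<\infty .$$
The interfaces move by
$$\partial_tf_j=V_j[f,b(t)],\qquad V_j:=v^-\cdot n_j. \tag{2}$$

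The bottom pressure $b\in BUC([0,\infty);C^{1+\alpha}(\mathbb R^d))$ is given, and is absent if $H=\infty$. We treat two cases, labelled by the order $m$ of the equation:

- $m=1$: all $\sigma_j=0$;
- $m=3$: all $\sigma_j>0$.

In both cases the leading-order scaling preserves $\|\nabla f\|_\infty$. For $m=1$ the Rayleigh–Taylor condition is the positivity of
$$a_j=(\nabla p^+-\nabla p^-)\cdot n_j=\gamma_{j-1}-\gamma_j+(\mu_{j-1}-\mu_j)V_j .$$

### 1.2 Previous results

Escher, Matioc and Walker [EMW] studied the periodic problem with $d=1$, $N=2$, $H<\infty$ and air on top. They proved well-posedness in the little Hölder space $h^{2+\alpha}$ for $m=1$, under the Rayleigh–Taylor condition, and in $h^{4+\alpha}$ for $m=3$. The best later results that allow a viscosity contrast are the following.

- **Subcritical data.** A single interface in $H^s(\mathbb R^d)$, $s>1+d/2$, is treated by Nguyen–Pausader [NP] and Matioc–Prokert [MP], and with surface tension by H. Q. Nguyen [N1]. Bierler–Matioc [BM] treat two interfaces in $H^s(\mathbb R)$, $s>3/2$.
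- **Small critical data, $m=1$, $N=1$.** Global solutions were obtained in the Wiener algebra by Gancedo, García-Juárez, Patel and Strain [GGPS], and in $\dot B^1_{\infty,1}$ by H. Q. Nguyen [N2].
- **Large critical data, $m=1$.** Abels, Matioc and Walker [AMW] prove well-posedness in $B^{1+1/p}_{p,1}(\mathbb R)$, $1<p<\infty$, for $d=N=1$.
- **Large log-critical data, $m=3$, $N=1$.** Chen, Hu and Q.-H. Nguyen [CHN2] treat $H^1\cap\dot C^{1,\log^\varkappa}$, $\varkappa>1$, in any dimension and with rigid walls. They indicate the analogous result for $m=1$. They note that their method needs the logarithm because of the viscosity jump, even without walls.

For equal viscosities, $C^1$ data are covered by [CNX] when $m=1$ and by [CHN1] when $m=3$, $d=1$. For a single fluid without surface tension, the comparison principle gives a global theory of Lipschitz solutions [DGN].

### 1.3 New results

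Set
$$\beta_f(r)=r^{-1}\sup_{|z|\le r}\|f(\cdot+z)+f(\cdot-z)-2f\|_\infty .$$
The norm of $B^1_{\infty,1}$ is $\|f\|_\infty+\sum_{k\ge0}\beta_f(2^{-k})$. We have $B^1_{\infty,1}\subset BUC^1$, and $\beta_f(0+)=0$ for every $f\in BUC^1$.

Let $L\ge1$, and let $\omega$ be a *modulus*, meaning a bounded nondecreasing function with $\omega(0+)=0$. The class $\mathcal D(L,\omega)$ consists of the configurations $f^0$ with the following properties.

- **(D1)** $\|f^0\|_{W^{1,\infty}}\le L$, the gaps are at least $1/L$, and $\beta_{f^0}\le\omega$.
- **(D2)** If $m=1$, the velocity $v^0=v[f^0,b(0)]$ satisfies $\|v^0\|_\infty\le L$ and $a_j\ge1/L$ a.e. for all $j$. Moreover $\|v[f^0,b(t)]-v^0\|_\infty\le\omega(t)$.

Section 2 shows that these quantities are well defined. The last requirement is void if $b$ is absent or independent of time.

A *classical solution* is a path of configurations $f\in C([0,T];C_b)\cap C^1((0,T];C_b)$ that is locally bounded in $C^{m+\alpha}$ on $(0,T]$ and satisfies (2) for $t>0$.

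**Theorem 1.** Given $L$ and $\omega$, there is $T>0$ such that every $f^0\in\mathcal D(L,\omega)$ is the initial value of exactly one classical solution on $[0,T]$ satisfying
$$\|f(t)-f^0\|_\infty=O(t^{1/m}),\qquad t^{(m-1+\alpha)/m}[\nabla^mf(t)]_\alpha\to0\qquad(t\to0).\tag{3}$$
These bounds are uniform on $\mathcal D(L,\omega)$. Furthermore:

1. If $m=1$, the velocity stays bounded and $a_j\ge1/(2L)$.
2. For $t>0$, $f(t)$ is real analytic, with radius of analyticity at least $ct^{1/m}$.
3. Two such solutions satisfy $\sup_t\|f(t)-\tilde f(t)\|_\infty\le C\|f^0-\tilde f^0\|_\infty^{1/2}$.

For fixed $L,\omega$, the constants depend on $b$ only through $\sup_t\|b(t)\|_{C^{1+\alpha}}$.

**Theorem 2.** Define a space $E$ and a set $\mathcal O$ as follows.

- For $m=1$, let $E=B^1_{\infty,1}$. Every configuration in $E$ has bounded velocity and continuous $a_j$. Let $\mathcal O$ be the set of those with $\inf a_j>0$ for all $j$, at bottom pressure $b(0)$.
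- For $m=3$, let $E=BUC^1$, and let $\mathcal O$ be the set of all configurations in $E$.

Then $\mathcal O$ is open, and each compact set $\mathcal C\subset\mathcal O$ lies in some $\mathcal D(L,\omega)$. For $f^0\in\mathcal C$, the solution of Theorem 1 belongs to $C([0,T];E)$ and is the only classical solution in that space. The map $f^0\mapsto f$ is continuous from $\mathcal C$ to $C([0,T];E)$.

The $2+\alpha$ and $4+\alpha$ derivatives required in [EMW] are thus both reduced to the critical single derivative, for all $d$ and $N$. Neither periodicity nor decay is assumed. Periodic data give periodic solutions, by uniqueness.

For $m=1$, Theorem 2 reaches the endpoint $p=\infty$ of the scale in [AMW], in every dimension. The space $B^1_{\infty,1}$ contains every $B^{1+d/p}_{p,1}$, as well as $C^{1,\mathrm{Dini}}$ and hence $C^{1,\log^\varkappa}$ for $\varkappa>1$. It also contains $\sum_k k^{-2}2^{-2^k}\cos(2^{2^k}x_1)$, which lies in none of these spaces, even locally. For $m=3$, Theorem 2 removes the logarithmic loss caused by the viscosity jump.

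We do not treat rigid walls or corners, and we do not study the persistence of $L^p$-based norms.

**Method.** We linearize about a time-dependent mollification of $f^0$. The key estimate says that moving the interfaces by $\delta$ changes a bounded velocity by $O((\delta/\rho)^{1/2})$ in mean square on balls of radius $\rho$. Since $a_j$ is affine in $V_j$, its positivity survives averaging. The linearized operator is then locally close to a constant-coefficient parabolic one.

We use several established techniques: Campanato iteration by compactness, as in [AL]; time-weighted Hölder norms, as in [CNX, CHN1]; frozen symbols, as in [EMW, NP]; and Angenent's parameter trick [A].

## 2. The elliptic problem

### 2.1 Notation

Put
$$|h|_{k,r}=\sum_{i\le k}r^i\|\nabla^ih\|_\infty+r^{k+\alpha}[\nabla^kh]_\alpha,$$
and write $|h|_{k,r,U}$ for this norm on a set $U$. We use the standard interpolation inequalities between its terms. We also use
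$$\beta_h(s)\le\min\big(4\|h\|_\infty/s,\ 2s^\alpha[\nabla h]_\alpha\big),\qquad \sum_k\beta_h(2^{-k})\le C\|h\|_\infty^{\frac\alpha{1+\alpha}}[\nabla h]_\alpha^{\frac1{1+\alpha}},\tag{4}$$
where the second inequality follows from the first.

Fix an even mollifier $0\le\phi\in C_c^\infty(B_1)$, and write $\psi_r=r^{-d}\psi(\cdot/r)$. If $\psi\in C_c^\infty(B_1)$ is even with mean zero and $i\ge2$, then
$$\|f-\phi_r*f\|_\infty+r^i\|\nabla^i\phi_r*f\|_\infty+|\psi_r*f|_{k,r}\le Cr\beta_f(r).\tag{5}$$
For derivatives of even order this follows by symmetrizing the convolution. The other terms follow by interpolation. In particular, on each ball of radius $r$, $f$ is within $Cr\beta_f(r)$ of an affine function.

Call a family of configurations *tame* if it is bounded in $W^{1,\infty}$, its gaps are bounded below, and
$$\sup_f\#\{k\ge0:\beta_f(2^{-k})>\varepsilon\}<\infty\quad\text{for every }\varepsilon>0 .$$
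Condition (D1) defines a tame family. A tame family remains tame if we adjoin its mollifications at small scales. By (4), the same is true if we adjoin all $f+h$ with $|h|_{1,r}\le Kr$, for fixed $K$ and all small $r$.

In this section all configurations belong to a tame family, and $r\le r_*$, where $r_*$ is small compared with the gaps. Constants may depend on the family, but not on $r$, $\gamma$ or $b$.

Put $\kappa=1/\mu$ in $\Omega$. Vector fields are extended by zero outside $\Omega$, and their Hölder seminorms are taken in each layer separately. Define
$$\|F\|_{\mathcal E_r}=r^{-1/2}\|F\|_{\mathcal M}+|F|_{0,r}.$$
If $F$ is supported in the strips $\Sigma_r=\bigcup_j\{|y-f_j|<r\}$, then
$$\|F\|_{\mathcal M}\le Cr^{1/2}\|F\|_\infty .\tag{6}$$
Fix $\chi\in C_c^\infty(-1,1)$ with $\chi=1$ on $[-\frac14,\frac14]$ and $|\chi'|\le2$. Set $\chi_j=\chi((y-f_j(x))/r)$.

### 2.2 A Morrey estimate

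**Lemma 3.** For $F\in\mathcal M$ there is exactly one field $\Pi F\in\mathcal M$ that is divergence free in $\Omega$ and has the form $F-\kappa\nabla u$, with $u\in H^1_{\rm loc}(\mathbb R^{d+1})$ vanishing outside $\Omega$. It satisfies $\|\Pi F\|_{\mathcal M}\le C\|F\|_{\mathcal M}$. The same holds for a single flat interface $y=\zeta\cdot x$ with $H=\infty$.

*Proof.* Call a ball $B_R$ *$\varepsilon$-flat* if, inside it, all interfaces and the bottom lie within $\varepsilon R$ of one hyperplane. We claim that there is $C_0$ with the following property. For each $\theta<1/8$ there is $\varepsilon>0$ such that
$$\int_{B_{\theta R}}|\nabla w|^2\le C_0\theta^{d+1}\int_{B_R}|\nabla w|^2\tag{7}$$
whenever $B_R$ is $\varepsilon$-flat, $w\in H^1(B_R)$ vanishes outside $\Omega$, and $\operatorname{div}(\kappa\nabla w)=0$ in $B_R\cap\Omega$.

Rescale to $R=1$, and consider a sequence with $\varepsilon\to0$ and $\|\nabla w\|_{L^2(B_1)}=1$. Along a subsequence the hyperplanes converge. Each side of the limit is eventually filled, on compact subsets, by one fixed fluid or by the complement of $\Omega$.

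Every point outside $\Omega$ is the vertex of a cone of fixed aperture outside $\Omega$. So if $B_{1/2}\not\subset\Omega$, Poincaré's inequality bounds $w$ in $H^1(B_1)$. Otherwise we subtract the mean of $w$ on $B_{1/2}$. In either case a subsequence converges in $L^2(B_{1/2})$, and weakly in $H^1(B_{1/2})$, to some $w_\infty$.

The limit solves a flat transmission problem with constant coefficients on each side, or vanishes on one side and is harmonic on the other, or is zero. By reflection, $\|\nabla w_\infty\|_{L^\infty(B_{1/4})}\le C$. Caccioppoli's inequality gives
$$\limsup\int_{B_\theta}|\nabla w|^2\le C\theta^{-2}\int_{B_{2\theta}}|w_\infty-c|^2\le C\theta^{d+1}.$$
Here $c=w_\infty(0)$ if $B_{2\theta}\subset\Omega$ along the subsequence. Otherwise $c=0$, and $w_\infty$ vanishes somewhere in $\overline{B}_{2\theta}$. The last constant is independent of $\theta$, which proves the claim.

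Fix a dyadic $\theta$ with $4C_0\theta\le1/2$. Suppose that $F-\kappa\nabla u$ is divergence free in $\Omega$ and $u=0$ outside $\Omega$. Fix a centre and put $I(R)=R^{-d}\int_{B_R}|\nabla u|^2$. The homogeneous solution $w$ with $u-w\in H^1_0(B_R\cap\Omega)$ satisfies $\|\nabla(u-w)\|_{L^2(B_R)}\le C\|F\|_{L^2(B_R)}$. On $\varepsilon$-flat balls, (7) therefore gives
$$I(\theta R)\le\tfrac12I(R)+C\|F\|_{\mathcal M}^2 .$$

All but boundedly many of the radii $\theta^k$, $k\in\mathbb Z$, give $\varepsilon$-flat balls. For small radii this is tameness. For large radii it holds because all the surfaces lie in a fixed horizontal slab. At the remaining radii we use $I(\theta R)\le\theta^{-d}I(R)$.

If $I$ is bounded as $R\to\infty$, iteration from arbitrarily large radii gives $\sup I\le C\|F\|^2_{\mathcal M}$. This proves the estimate and uniqueness. For $F\in L^2\cap\mathcal M$, the Lax–Milgram theorem gives a solution with $\nabla u\in L^2$, to which the estimate applies. For general $F$, truncate and take a weak limit. ∎

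We use the classical local Schauder estimate for Dirichlet and transmission problems ([GT, §8.11], [XB], [D]). Suppose that $|\nabla f|_{0,r}\le K$, that $z=F-\kappa\nabla u$ is divergence free in $B_{2r}\cap\Omega$, and that $u=0$ outside $\Omega$. Then
$$|z|_{0,r,B_r}\le C_K\Big(r^{-(d+1)/2}\|z\|_{L^2(B_{2r})}+|F|_{0,r,B_{2r}}\Big).\tag{8}$$
Together with Lemma 3, this shows that *$\Pi$ is bounded on $\mathcal E_r$, uniformly in $r$, when $|\nabla f|_{0,r}\le K$.*

If $z\in\mathcal M$ is divergence free in $\Omega$, its normal trace $z\cdot n_j$ is the distribution $\psi\mapsto\int_{\Omega_{j-1}}z\cdot\nabla(\psi(x)\chi_j)$. It does not depend on $r$. Letting $r\to0$, and using Cauchy–Schwarz, respectively, we get
$$\|z\cdot n_j\|_\infty\le C\|z\|_\infty,\qquad \|\psi_r*(z\cdot n_j)\|_\infty\le C_\psi r^{-1/2}\|z\|_{\mathcal M}\quad(\psi\in C_c^\infty).\tag{9}$$

### 2.3 The velocity and its dependence on the interfaces

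Choose a function $P$, linear in $(\gamma,b)$, that vanishes on a slab containing all the strips $\Sigma_{r_*}$ and has the following form elsewhere.

- Above the slab, $P$ is a smooth function of $y$, equal to $-\gamma_Ny$ for large $y$.
- Below it, if $H=\infty$, $P$ is a smooth function of $y$, equal to $-\gamma_0y$ for very negative $y$.
- Below it, if $H<\infty$, $P$ equals $P_b$, the Poisson extension of $b$ times a cutoff in $y$ that is $1$ near the bottom.

Then $G=\nabla P+\gamma e$ is supported in a slab, and $\|G\|_{\mathcal E_1}\le CG_0$, where $G_0=|\gamma|+\|b\|_{C^{1+\alpha}}$.

For $g=(g_1,\dots,g_N)$ put $q(g)=-\sum_j\sigma_jg_j(x)\chi_j1_{\{y<f_j\}}$. Its gradient is taken layerwise. Writing $p=P+q(\mathcal K(f))+u$ shows that the unique solution of (1) is
$$v[f,b]=-\Pi\big(\kappa G+\kappa\nabla q(\mathcal K(f))\big).\tag{10}$$
For $m=1$ we have $q=0$, and no further regularity of $f$ is needed. For $m=3$ we use (10) only when $f\in C^{3+\alpha}$.

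To compare $v=v[f,b]$ with $\tilde v=v[f+h,b]$, where $\|h\|_\infty\le r/4$, set
$$\eta=\sum_j\chi_jh_j,\qquad Z(x,y)=(x,y+\eta).$$
The map $Z$ is bi-Lipschitz, sends the layers of $f$ to those of $f+h$, and is the identity off $\Sigma_r$. The Piola transform $\hat v=(\det DZ)\,DZ^{-1}(\tilde v\circ Z)$ is divergence free and has the same normal traces as $\tilde v$. Darcy's law becomes
$$\mu Q\hat v=-\nabla(\tilde p\circ Z)-\gamma(e+\nabla\eta),\qquad Q=\frac{(I+\nabla\eta\otimes e)(I+e\otimes\nabla\eta)}{1+\partial_y\eta}.$$
Subtracting Darcy's law for $v$, we find that $z=\hat v-v$ satisfies
$$
\begin{gathered}
z=-\Pi\Big((Q-I)(v+z)+\kappa\gamma\nabla\eta+\kappa\nabla q\big(\mathcal K(f+h)-\mathcal K(f)\big)\Big),\\
z\cdot n_j=V_j[f+h,b]-V_j[f,b].
\end{gathered}\tag{11}
$$

**Lemma 4.** Let $m=1$ and $\|\tilde f-f\|_\infty\le\delta\le r_*/4$. Suppose that $\tilde v=v[\tilde f,b]$ is bounded. Then, for $\rho\le r_*$ and $\psi\in C_c^\infty$,
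$$\|\tilde v-v\|_{\mathcal M}+\rho^{1/2}\big\|\psi_\rho*(V[\tilde f,b]-V[f,b])\big\|_\infty\le C_\psi\,\delta^{1/2}(G_0+\|\tilde v\|_\infty).$$

*Proof.* Take $r=4\delta$ and $h=\tilde f-f$, so that $\|\nabla\eta\|_\infty\le C$. The argument of $\Pi$ in (11) and the field $\tilde v-\hat v$ are both supported in $\Sigma_r$ and bounded by $C(G_0+\|\tilde v\|_\infty)$. Apply (6), Lemma 3 and (9). ∎

**Lemma 5.** Suppose $|\nabla f|_{m-1,r}\le K$. There are $c,C>0$, depending also on $K$, such that $h\mapsto z\in\mathcal E_r$ extends holomorphically to the complex ball $|h|_{m,r}<cr$, with
$$\|z\|_{\mathcal E_r}\le Cr^{-1}|h|_{m,r}\big(|v|_{0,r}+G_0+|\sigma|r^{-2}\big).\tag{12}$$
Its derivative at $0$ in the direction $w$ is $\Pi F$, where $\eta=\sum_j\chi_jw_j$ and
$$F=(\partial_y\eta)v-(v\cdot\nabla\eta)e-\kappa(\mu v\cdot e+\gamma)\nabla\eta-\kappa\nabla q(\mathcal K'(f)w).\tag{13}$$

*Proof.* On this ball $Q$ is holomorphic in $h$, and $|Q-I|_{0,r}+|\nabla\eta|_{0,r}\le Cr^{-1}|h|_{1,r}$. For $m=3$, the curvature term in (11) is holomorphic and is bounded in $|\cdot|_{0,r}$ by $Cr^{-3}|h|_{3,r}$. All these terms are supported in $\Sigma_r$, so (6) applies to them. For small $c$, the linear equation (11) for $z$ is uniquely solved by a Neumann series, both in $\mathcal M$ and in $\mathcal E_r$. This gives holomorphy and (12). Differentiating (11) gives (13). ∎

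**Lemma 6.** Let $m=1$, and let $\mathcal C$ be a compact set of configurations in $B^1_{\infty,1}$. Then $\|v[f,b]\|_\infty\le CG_0$ on $\mathcal C$, and $f\mapsto V[f,b]$ is continuous from $\mathcal C$ to $C_b$.

*Proof.* Put $\beta_k=\beta_f(2^{-k})$. The tails of $\sum\beta_k$ tend to zero uniformly on $\mathcal C$. For $k\ge k_0$, with $k_0$ large, let
$$r=2^{-k},\qquad f^{(k)}=\phi_r*f,\qquad v^{(k)}=v[f^{(k)},b],\qquad M_k=\|v^{(k)}\|_\infty+G_0 .$$
These configurations form a tame family, and $M_{k_0}\le CG_0$ by (10).

By (5), $|f^{(k+1)}-f^{(k)}|_{1,r}\le Cr\beta_k$. By (8), $|v^{(k)}|_{0,r}\le CM_k$. So (12) gives $\|z\|_\infty\le C\beta_kM_k$ for this pair. Since $|DZ-I|\le C\beta_k$, it follows that
$$M_{k+1}\le(1+C\beta_k)M_k,\qquad \|V[f^{(k+1)},b]-V[f^{(k)},b]\|_\infty\le C\beta_kM_k .$$
Thus $M_k\le CG_0$, and $V[f^{(k)},b]$ converges in $C_b$, uniformly on $\mathcal C$. By Lemma 4, $v^{(k)}\to v[f,b]$ in $\mathcal M$, and the limit of the traces is $V[f,b]$. Each map $f\mapsto V[f^{(k)},b]$ is continuous by Lemma 5, so the limit is continuous. ∎

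## 3. An approximate solution

From now on $f^0\in\mathcal D=\mathcal D(L,\omega)$, constants may depend on $\gamma$ and $\sup_t\|b(t)\|_{C^{1+\alpha}}$, and
$$r=t^{1/m},\qquad\Phi(t,f)=V[f,b(t)].$$
Given $K$ and a modulus $\omega_1$, let
$$\mathcal S(t)=\big\{f:\ \|f-f^0\|_\infty\le Kr,\quad r^{m-1+\alpha}[\nabla^mf]_\alpha\le\omega_1(t)\big\}.$$
The symbol $o(1)$ refers to $t\to0$. It is uniform in $f^0\in\mathcal D$, in the elements of these sets, and in space.

By (5), $\phi_r*f^0\in\mathcal S(t)$ for suitable $K,\omega_1$. For any $f\in\mathcal S(t)$, interpolation then gives $|\nabla(f-\phi_r*f^0)|_{m-1,r}=o(1)$. Hence the sets $\mathcal S(t)$, for small $t$, form a tame family. Moreover, if $\Lambda,\ell\ge1$ are fixed and $t/\Lambda\le s\le t$, then
$$|\nabla\tilde f-\nabla f(x_0)|_{m-1,r,B_{\ell r}(x_0)}=o(1)\qquad\text{for }f\in\mathcal S(t),\ \tilde f\in\mathcal S(s).\tag{14}$$

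If $m=3$, then (10) and (14) give, for $f\in\mathcal S(t)$,
$$r^2\|v[f,b(t)]\|_{\mathcal E_r}\le Cr^{3/2}+Cr|\mathcal K(f)|_{1,r}=o(1).\tag{15}$$
For $m=1$ the substitute for (15) is the next lemma.

**Lemma 7.** Let $m=1$, $V^0=V[f^0,b(0)]$, $f\in\mathcal S(t)$ and $v=v[f,b(t)]$.

- **(a)** For small $t$, $\|v\|_\infty\le C$. Also $t^\alpha[v]_\alpha=o(1)$.
- **(b)** Fix $\Lambda$, and let $t/\Lambda\le s\le t$ and $\tilde f\in\mathcal S(s)$. The one-sided traces of $v$ and of $v[\tilde f,b(s)]$ on corresponding interfaces, viewed as functions of $x$, differ by $o(1)$.
- **(c)** $\|\psi_t*V^0\|_\infty=o(1)$ for every $\psi\in C_c^\infty$ with mean zero.
- **(d)** $|\Phi(t,f)-\phi_t*V^0|_{0,t}=o(1)$. In particular, $f$ satisfies $a_j\ge1/(2L)$ for small $t$.

*Proof.* Lemma 4 with $\tilde f=f^0$, together with (D2) and (9), gives for every ball of radius $\rho\le r_*$
$$\rho^{-(d+1)/2}\|v-v^0\|_{L^2(B_\rho)}+\|\phi_\rho*(\Phi(t,f)-V^0)\|_\infty\le C(t/\rho)^{1/2}+C\omega(t).\tag{16}$$
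In each part below we fix a large $\ell$ and put $R=\ell t$. We first let $t\to0$ and then $\ell\to\infty$. The constants $C$ do not depend on $\ell$.

(a) For small $t$ we have $R^\alpha[\nabla f]_\alpha\le1$. So (8) and (16) give $|v|_{0,R}\le C$. In particular $t^\alpha[v]_\alpha\le C\ell^{-\alpha}$.

(b) For small $c=c(L)$, the ball of radius $cR$ centred at $(x,f_j^0(x)\pm R)$ lies in the same layer for $f$ and for $\tilde f$. By (a), each velocity differs on this ball by $o(1)$ from its trace at $x$. By (16), the root mean square of the difference of the two velocities on the ball is at most $C\ell^{-1/2}+o(1)$.

(c) Let $g=\phi_R*f^0$. Part (a), at time $R$ and with the constant bottom pressure $b(0)$, gives $|V[g,b(0)]|_{0,R}\le C$. Hence $\|\psi_t*V[g,b(0)]\|_\infty\le C\ell^{-\alpha}$. Lemma 4 with $\delta=CR\omega(R)$ now gives
$$\|\psi_t*V^0\|_\infty\le C\ell^{-\alpha}+C(\ell\,\omega(\ell t))^{1/2}.$$

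(d) By (a), $t^\alpha[\Phi(t,f)]_\alpha=o(1)$. So (16) gives $\|\Phi(t,f)-\phi_R*V^0\|_\infty\le C\ell^{-1/2}+o(1)$. Apply (c) to $\phi_\ell-\phi$ to replace $\phi_R$ by $\phi_t$. Apply it to $\nabla\phi$ to get $t^\alpha[\phi_t*V^0]_\alpha=o(1)$. Finally, $a_j$ is affine in $V_j$ and $\phi\ge0$, so the lower bound follows from (D2). ∎

Define
$$\bar f(t)=\phi_t*(f^0+tV^0)\quad(m=1),\qquad\bar f(t)=\phi_r*f^0\quad(m=3).$$
By (5) and Lemma 7(c), $\bar f(t)\in\mathcal S(t)$ for suitable $K,\omega_1$ depending only on $\mathcal D$. The function $\psi=-\operatorname{div}(x\phi)$ is even with mean zero, and
$$\partial_t\bar f=\phi_t*V^0+t^{-1}\psi_t*f^0+\psi_t*V^0\quad(m=1),\qquad\partial_t\bar f=(3t)^{-1}\psi_r*f^0\quad(m=3).$$
So (5), (15) and Lemma 7 give, for *every* choice of $K$ and $\omega_1$,
$$r^{m-1}|\Phi(t,f)-\partial_t\bar f(t)|_{0,r}=o(1)\qquad\text{for all }f\in\mathcal S(t).\tag{17}$$

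## 4. The linearized problem

Set
$$\mathcal L(t)=D_f\Phi(t,\bar f(t)),\qquad \mathcal R(h)=\Phi(t,\bar f+h)-\Phi(t,\bar f)-\mathcal L(t)h .$$
By Lemma 5, Lemma 7(a) and (15), the map $h\mapsto r^{m-1}\Phi(t,\bar f+h)$ is holomorphic on $|h|_{m,r}<cr$ and uniformly bounded there in $|\cdot|_{0,r}$. Cauchy's estimates give
$$|\mathcal L(t)w|_{0,r}\le Ct^{-1}|w|_{m,r},\qquad|\mathcal R(h)-\mathcal R(\tilde h)|_{0,r}\le C\varepsilon t^{-1}|h-\tilde h|_{m,r},\tag{18}$$
the second when $|h|_{m,r},|\tilde h|_{m,r}\le\varepsilon r$ and $\varepsilon\le c/2$.

Fix $(t,x_0)$. For each $j$, let $\zeta$, $v^\pm$ and $a_j$ be the slope, the velocity traces and the Rayleigh–Taylor coefficient of the $j$th interface of $\bar f(t)$ at $x_0$. Put $\lambda(\xi)=\big((1+|\zeta|^2)|\xi|^2-(\zeta\cdot\xi)^2\big)^{1/2}$. Define $A=\operatorname{diag}(A_j)$ by
$$(\mu_{j-1}+\mu_j)A_j(\xi)=\begin{cases}\dfrac{a_j\lambda(\xi)}{1+|\zeta|^2}+i(\mu_{j-1}v^-+\mu_jv^+)\cdot(\xi,0),&m=1,\\[2ex]\dfrac{\sigma_j\lambda(\xi)^3}{(1+|\zeta|^2)^{3/2}},&m=3.\end{cases}$$

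For small $t$ these symbols are homogeneous of degree $m$, uniformly smooth on the unit sphere, and satisfy $\operatorname{Re}A_j\ge c|\xi|^m$. Let $k_\tau$ be the kernel of $e^{-\tau A(D)}$, and let $\Delta_l$ be the dyadic frequency projections. The usual dyadic decomposition of such symbols gives
$$
\begin{gathered}
|A(D)w|_{0,r}\le Cr^{-m}|w|_{m,r},\qquad \|\Delta_lk_\tau\|_{L^1}\le Ce^{-c\tau2^{ml}},\\
|\nabla^ik_\tau(x)|\le C_i\,\tau(\tau^{1/m}+|x|)^{-d-m-i}.
\end{gathered}\tag{19}
$$

**Lemma 8.** Fix $\Lambda\ge1$. Uniformly in $x_0$, $w$ and $s\in[t/\Lambda,t]$,
$$|(\mathcal L(s)+A(D))w|_{0,r,B_{2\Lambda r}(x_0)}\le o(1)\,t^{-1}|w|_{m,r}.$$

*Proof.* Fix $j$, and take any sequence of $(f^0,b,t,s,x_0,w)$ with $t\to0$ and $|w|_{m,r}=r$. It suffices to prove the estimate along a subsequence.

Move the point $(x_0,\bar f_j(s,x_0))$ to the origin. Divide lengths and $w$ by $r$, and multiply velocities and $\gamma$ by $r^{m-1}$. The other interfaces and the bottom recede to infinity. Call the rescaled $j$th interface $g$.

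By (14), along a subsequence $\nabla g$ converges to a constant $\zeta$ in $C^{m-1+\alpha}_{\rm loc}$. By Lemma 7 or (15), the velocity converges on each side to a constant $v^\pm$, locally in $C^\alpha$. For $m=3$ the limits of $v$ and $\gamma$ are zero. By (14) and Lemma 7(b), the parameters of $A$ have these same limits. We may therefore replace $A_j$ by its limit.

*Step 1: reduction to a flat interface.* Let $z=\Pi F$ with $F$ as in (13). Both $F$ and $z$ are bounded in $\mathcal E_1$. Let $F^\flat$ and $z^\flat$ be the corresponding fields for the interface $y=\zeta\cdot x$, formed with the limiting constants and the same $w_j$. They too are bounded in $\mathcal E_1$.

Let $\hat z$ be the Piola transform of $z$ under the shear $S(x,y)=(x,y+g(x)-\zeta\cdot x)$. These shears are uniformly bi-Lipschitz, and $DS\to I$ in $C^\alpha_{\rm loc}$. Also $F\circ S-F^\flat\to0$ locally in piecewise $C^\alpha$.

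So on each fixed ball, $\hat z-z^\flat$ is eventually divergence free in the fluid region and has the form $F'-\kappa\nabla u$. Here $F'\to0$ in piecewise $C^\alpha$, and $u=0$ in the air if the upper side is air.

The fields $\hat z-z^\flat$ are bounded in $\mathcal M$, and locally in piecewise $C^\alpha$. A subsequence converges locally uniformly on each side. Its limit lies in $\mathcal M$, is divergence free in the fluid region, and has the form $-\kappa\nabla u$. It therefore vanishes by Lemma 3. Now (8) shows that $\hat z-z^\flat\to0$ locally in piecewise $C^\alpha$.

It remains to prove that $z^\flat\cdot n=-A_j(D)w_j$, where $n=(-\zeta,1)$.

*Step 2: the flat operator.* We may assume $w_j\in C_c^\infty$. Indeed, if $w_j$ is cut off at radii tending to infinity, both sides converge as distributions. For the left side this follows from the bound and the uniqueness in Lemma 3.

Then $z^\flat=F^\flat-\kappa\nabla u$ with $\nabla u\in L^2$. Put
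$$\pi=u+(\mu v\cdot e+\gamma)\eta+q(\mathcal K'w_j),$$
where $\mathcal K'=-(1+|\zeta|^2)^{-3/2}\lambda(D)^2$ is the linearized curvature. By (13),
$$z^\flat=(\partial_y\eta)v-(v\cdot\nabla\eta)e-\kappa\nabla\pi .$$
The sum of the first two terms is divergence free on each side. So $\pi$ is harmonic on each side, with gradient in $L^2$. The Fourier transform gives $n\cdot\nabla\pi^\pm=\mp\lambda(D)\pi^\pm$.

On the interface, $\nabla\eta=(\nabla w_j,0)$. With $\mu^-=\mu_{j-1}$ and $\mu^+=\mu_j$, we obtain
$$\mu^\pm\big(z^\flat\cdot n+v^\pm\cdot(\nabla w_j,0)\big)=\pm\lambda(D)\pi^\pm .\tag{20}$$
This also holds on an air side, where $\mu^+=0$ and $\pi^+=0$.

If $m=1$, continuity of the pressure gives $\nabla p^+-\nabla p^-=a_jn/|n|^2$, a relation that passes to the limit. Since $\mu v\cdot e+\gamma=-\partial_yp$, we get $\pi^--\pi^+=a_jw_j/(1+|\zeta|^2)$. If $m=3$, then $\pi^--\pi^+=-\sigma_j\mathcal K'w_j$. In both cases, adding the two equations (20) gives $z^\flat\cdot n=-A_j(D)w_j$. ∎

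For $\theta\in\{\frac1m,\frac1{2m}\}$, let $X_\theta$ and $Y_\theta$ be the Banach spaces of functions in $C((0,T];C_b)$ with finite norms
$$\|h\|_{X_\theta}=\sup_{t\le T}t^{-\theta}|h(t)|_{m,t^{1/m}},\qquad\|F\|_{Y_\theta}=\sup_{t\le T}t^{1-\theta}|F(t)|_{0,t^{1/m}} .$$

**Lemma 9.** For small $T$ and each $F\in Y_\theta$, there is exactly one $h\in X_\theta$ with $\partial_th\in Y_\theta$ and $\partial_th-\mathcal Lh=F$. It satisfies $\|h\|_{X_\theta}\le C\|F\|_{Y_\theta}$, with $C$ independent of $T$.

*Proof.* The Duhamel operator $\mathcal Tg(t)=\int_0^tk_{t-s}*g(s)\,ds$ is bounded from $Y_\theta$ to $X_\theta$. To see this, scale to $t=1$ and use (19). For $s\le1/2$, all derivatives of $k_{1-s}$ are bounded in $L^1$, and $s^{\theta-1}$ is integrable. The part $s\ge1/2$ is bounded, and its $l$th dyadic block is at most $C2^{-l(m+\alpha)}\|g\|_{Y_\theta}$ for $l\ge0$.

Now let $h$ be a solution. Fix $(t,x_0)$, the corresponding symbol $A$, and $\Lambda\ge4$. Since $h(0+)=0$, we have $h=\mathcal Tg$ with
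$$g=F+(\mathcal L+A(D))h,\qquad\|g\|_{Y_\theta}\le\|F\|_{Y_\theta}+C\|h\|_{X_\theta}.$$
On $(0,t]$ split $g=g_1+g_2+g_3$, where
$$g_1=g\,1_{\{s<t/\Lambda\}},\qquad g_2=\chi\Big(\frac{|x-x_0|}{2\Lambda r}\Big)\,g\,1_{\{s\ge t/\Lambda\}} .$$
We estimate the three contributions to $t^{-\theta}|h(t)|_{m,r,B_r(x_0)}$.

- That of $g_1$ is at most $Ct^{-\theta}\|g\|_{Y_\theta}\int_0^{t/\Lambda}s^{\theta-1}ds\le C\Lambda^{-\theta}\|g\|_{Y_\theta}$.
- That of $g_2$ is at most $C\|F\|_{Y_\theta}+o(1)\|h\|_{X_\theta}$. This follows from Lemma 8 and the bound for $\mathcal T$, which does not use continuity in time.
- That of $g_3$ is at most $C\Lambda^{-m}\|g\|_{Y_\theta}$ by (19), because $g_3$ vanishes on $B_{\Lambda r/2}(x_0)$.

Taking the supremum over $(t,x_0)$ gives
$$\|h\|_{X_\theta}\le C\|F\|_{Y_\theta}+\big(C\Lambda^{-\theta}+o(1)\big)\|h\|_{X_\theta}.$$
Here $C$ is independent of $\Lambda$, and $o(1)\to0$ as $T\to0$ for fixed $\Lambda$. Choosing $\Lambda$ large and then $T$ small proves the estimate.

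The same proof applies uniformly to $\tau\mathcal L-(1-\tau)|D|^m$, $0\le\tau\le1$, whose frozen symbols are $\tau A+(1-\tau)|\xi|^m$. For $\tau=0$ the equation is solved by $\mathcal T$. The method of continuity gives existence for $\tau=1$. ∎

## 5. Proof of Theorem 1

**Existence.** Put $F_0=\Phi(t,\bar f)-\partial_t\bar f$. Then $f=\bar f+h$ solves (2) if
$$h=(\partial_t-\mathcal L)^{-1}\big(F_0+\mathcal R(h)\big).\tag{21}$$

The terms $F_0$, $\mathcal Lh$ and $\mathcal R(h)$ are continuous in time with values in $C_b$. Indeed, $\bar f$ and $h$ are continuous in $C^{m+\alpha'}$ for $\alpha'<\alpha$, Lemma 5 holds with $\alpha'$ in place of $\alpha$, and $v$ is affine in $b$.

By (17), $\|F_0\|_{Y_{1/m}}\to0$ as $T\to0$. By (18) and Lemma 9, the right side of (21) is a contraction of the ball $\|h\|_{X_{1/m}}\le\varepsilon$, for a fixed small $\varepsilon$ and all small $T$.

The fixed point satisfies $\|h\|_{X_{1/m}}\le C\|F_0\|_{Y_{1/m}}$ on each subinterval $(0,T']$. Hence $|h(t)|_{m,r}=o(r)$, which gives (3) uniformly on $\mathcal D$. Statement 1 follows from Lemma 7 after shrinking $T$.

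**Stability and uniqueness.** Let $\tilde f$ be any classical solution satisfying (3), with initial value $\tilde f^0$. Let $\delta>0$ satisfy $\|\tilde f^0-f^0\|_\infty\le\delta$. For $r\ge\delta$ we have $\tilde f(t)\in\mathcal S(t)$, with $K$ and $\omega_1$ independent of $\delta$.

Integrating (17) from time $\delta^m$ gives $\|\tilde f-\bar f\|_\infty\le C\delta+o(r)$. By interpolation with (3), $\tilde h=\tilde f-\bar f$ satisfies
$$|\tilde h(t)|_{m,r}\le C\delta+o(r)\qquad(r\ge\delta).$$
So there are $C_1$ and $T'>0$, independent of $\delta$, such that $|h|_{m,r},|\tilde h|_{m,r}\le\varepsilon r$ for $t_1:=(C_1\delta)^m\le t\le T'$.

Let $\vartheta$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. The function $w=\vartheta(t/t_1)(\tilde f-f)$ satisfies
$$(\partial_t-\mathcal L)w=\vartheta(t/t_1)\big(\mathcal R(\tilde h)-\mathcal R(h)\big)+t_1^{-1}\vartheta'(t/t_1)(\tilde f-f).$$
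Apply Lemma 9 on $(0,T']$ with $\theta=1/(2m)$, and use (18). This gives
$$\|w\|_{X_\theta}\le C\varepsilon\|w\|_{X_\theta}+Ct_1^{1/(2m)}.$$
We may assume $C\varepsilon\le1/2$. For $t\le2t_1$, (3) gives $\|\tilde f-f\|_\infty\le C\delta$ directly. Therefore $\|\tilde f-f\|_\infty\le C\delta^{1/2}$ on $[0,T']$.

If $\tilde f$ is the solution constructed from some $\tilde f^0\in\mathcal D$, then $T'$ and $C$ depend only on $\mathcal D$. Shrinking $T$ gives statement 3.

If $\tilde f^0=f^0$, letting $\delta\to0$ shows that $\tilde f=f$ near $t=0$. Suppose they agree up to a time $t_*\in(0,T)$. Then $f(t_*)\in C^{m+\alpha}$ satisfies (D1). If $m=1$, it satisfies (D2) for $b(t_*+\cdot)$, by statement 1 and the boundedness of $\Pi$ on $\mathcal E_r$. Both solutions satisfy (3) from time $t_*$, so they agree beyond $t_*$. Hence they agree on their whole common interval.

**Analyticity.** For $\nu\in\mathbb R^d$, the function $f^\nu(t,x)=f(t,x+r\nu)$ solves
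$$\partial_tf^\nu=V[f^\nu,b(t,\cdot+r\nu)]+\frac r{mt}\,\nu\cdot\nabla f^\nu .\tag{22}$$
We claim that the right side, evaluated at $\bar f+h$, extends holomorphically to complex $|\nu|<1$, $|h|_{m,r}<cr$, with $|\cdot|_{0,r}$ norm at most $Cr^{1-m}$. Only the dependence on $b$ needs proof.

Put $W=-\int_y^\infty\Delta P_b\,dy'$. The field $\kappa(\nabla P_b-We)$ is divergence free, so it is fixed by $\Pi$, and it is supported below the strips. Replacing $\nabla P_b$ by $We$ in (10) therefore does not change $v$ on $\Sigma_r$. Only these values of $v$ enter (11).

Since $\Delta P_b$ is supported away from the bottom, the horizontal translates of $We$ extend to a bounded holomorphic $\mathcal E_1$-valued function near $0\in\mathbb C^d$. Translation by $r\nu$ thus changes $v$ on $\Sigma_r$ by a holomorphic function of $\nu$, of size $O(r^{1/2})$ in $|\cdot|_{0,r}$. The Neumann series of Lemma 5 now proves the claim.

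Consequently, (22) is equation (21) with an additional forcing term. This term is holomorphic in $(\nu,h)$, bounded in $Y_{1/m}$, and zero at $\nu=0$. By Cauchy's estimates, its size and its Lipschitz constant in $h$ are $O(|\nu|)$. For small complex $\nu$ we therefore still have a contraction of the $\varepsilon$-ball, and its fixed point is holomorphic in $\nu$.

For small real $\nu$ and small $T$,
$$\|f^\nu-\bar f\|_{X_{1/m}}\le\|f-\bar f\|_{X_{1/m}}+C|\nu|\le\varepsilon,$$
so $f^\nu-\bar f$ is that fixed point. Hence $\nu\mapsto f(t,x+r\nu)$ extends holomorphically to a ball of fixed radius. This is statement 2. ∎

## 6. Proof of Theorem 2

Let $m=1$. By Lemma 6, the velocity is bounded, and $a_j\in C_b$ depends continuously on $f$ along convergent sequences in $E$. So $\mathcal O$ is open. Since $v$ is linear in $(\gamma,b)$, Lemma 6 also gives
$$\|v[f,b(t)]-v[f,b(s)]\|_\infty\le C\|b(t)-b(s)\|_{C^{1+\alpha}}$$
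on compact sets of configurations. Thus each compact $\mathcal C\subset\mathcal O$ lies in some $\mathcal D(L,\omega)$.

For $m=3$, openness is clear. The inclusion holds because $\beta_f(r)$ is bounded by the modulus of continuity of $\nabla f$ at $2r$.

**Continuity.** By (3), (4) and interpolation,
$$\|f(t)-\phi_r*f^0\|_{B^1_{\infty,1}}=o(1).$$
Also $\phi_r*f^0\to f^0$ in $E$, uniformly on $\mathcal C$. So $f(t)\to f^0$ in $E$ as $t\to0$, uniformly on $\mathcal C$.

For $t\ge t_0>0$, the solutions are bounded in $C^{1+\alpha}$, and they depend continuously on $(t,f^0)$ in $C_b$. By (4), they depend continuously on $(t,f^0)$ in $E$. Hence $f^0\mapsto f$ is continuous from $\mathcal C$ to $C([0,T];E)$.

**Uniqueness.** Let $\tilde f\in C([0,T];E)$ be a classical solution with initial value $f^0$. By the first part of this proof, the configurations $\tilde f(s)$ for small $s\ge0$ satisfy (D1) and (D2) relative to $b(s+\cdot)$, with common $L'$ and $\omega'$.

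For $s>0$, the shifted solution $\tilde f(s+\cdot)$ satisfies (3), because it is $C^1$ in time and bounded in $C^{m+\alpha}$. It therefore coincides with the solution of Theorem 1 on an interval independent of $s$. In particular it satisfies (3) uniformly in $s$. Letting $s\to0$ shows that $\tilde f$ itself satisfies (3). Theorem 1 now gives $\tilde f=f$. ∎
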